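# The Brownian half-plane excursion determines critical Liouville quantum gravity up to rotations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Aru, Holden, Powell and Sun coupled a Brownian half-plane excursion with a critical Liouville quantum gravity (LQG) disk decorated by the uniform exploration of a nested CLE$_4$. The decorated disk determines the excursion, but not conversely, and they conjectured that only a countable family of rotations is lost. We prove this conjecture. We attach an explicit angle to each branch point of the exploration, show that these angles are independent and uniform given the excursion, and show that the excursion and the angles determine the decorated disk. This gives a critical mating of trees theorem that is measurable in both directions. A main step, which does not involve LQG, is that the contact pattern of the uniform exploration determines its conformal structure.

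## 1 Introduction

The mating of trees theorem of Duplantier, Miller and Sheffield [DMS] has two halves. The first says that the boundary lengths of a space-filling SLE on a subcritical LQG surface evolve as a planar Brownian motion. The second says that this Brownian motion determines the surface and the curve. It is the second half that turns the theorem into a construction of LQG.

Aru, Holden, Powell and Sun [AHPS] proved the first half at the critical point $\gamma=2$, $\kappa=4$. They drew the uniform exploration of a nested CLE$_4$ on an independent critical quantum disk and obtained a Brownian half-plane excursion $X=(A,B)$. Here $A$ records a quantum distance to the boundary and $B$ records boundary lengths.

The second half fails as it stands. One can cut the disk along the boundary of an unexplored domain and glue it back with a twist, without changing $X$. It is conjectured in [AHPS, Section 5.2.1] that countably many such rotations account for all the missing information. The first open question of that paper asks for a critical mating of trees that is measurable in both directions, possibly with additional data. We prove the conjecture and thereby answer the question.

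### 1.1 Contributions

A *branch point* is a moment at which the exploration discovers a loop or splits an unexplored domain. Branch points correspond to local minima of $A$. To each branch point $b$ we attach an angle $U_b\in\mathbb R/\mathbb Z$. It records where on the boundary of the unexplored domain the event happens, as a fraction of quantum length, measured from a base point that is carried along by the exploration. Here is an informal version of our main result, Theorem 6.1.

**Theorem 1.1.** *Given $X$, the angles $U=(U_b)$ are independent and uniform. The pair $(X,U)$ determines, and is determined by, the rooted critical quantum disk with its nested CLE$_4$, uniform exploration and space-filling order, modulo conformal maps.*

Changing one angle amounts to regluing, with twists, the domains that meet at that branch point. So $X$ determines the surface up to countably many rotations, and all of them are needed.

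The subcritical proof does not carry over. There is no continuous space-filling curve, the loops are disjoint, and the carpet between them is not conformally removable. Our proof has three parts.

- The pattern of contacts between the domains of the exploration determines their conformal embedding (Theorem 3.1).
- Two successive unexplored domains are separated by a Poissonian necklace of critical quantum disks (Proposition 4.1).
- The pair $(X,U)$ drives a coalescing flow on the circle, and the contacts can be read off from this flow (Propositions 5.5–5.7).

Ang and Gwynne [AG] identified the surfaces inside the loops, and Kammerer [Kam] identified the unexplored surfaces. Their results do not say how these pieces are glued or whether the gluing fixes the conformal structure. The recent work on the CLE$_4$ metric [KKMT] and on FK maps at $q=4$ [OAI] concerns different questions, and we do not use it.

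Several of our tools are borrowed. We take the level-line description of the exploration from [WaWu, AS], and we reach $\gamma=2$ from below as in [HP, AHPS, Kam]. The covering arguments are in the spirit of [HK, JS, MMQ]. Identifying a conformal structure by way of quasiconformality also appears in [MT, OAI]. The stability estimate for the flow is the Yamada–Watanabe argument, as used for jump processes in [FL].

### 1.2 Outline

Section 2 collects the published results that we use. Section 3 proves the Euclidean rigidity theorem. Section 4 describes the necklaces. Section 5 defines the angles and recovers the contacts from them. Section 6 states and proves the main theorem.

## 2 Background

### 2.1 Two-valued sets

We normalize the Gaussian free field (GFF) so that its level lines have height gap $2$. Let $\Phi$ be a GFF with constant boundary value $m$ in a Jordan domain $O$. For $a<m<b$ with $b-a\ge2$, there is a unique thin local set $\mathbb A_{a,b}(O)$, connected to $\partial O$, such that $\Phi$ has boundary value $a$ or $b$ in each complementary component. It is a function of $\Phi$. We call the components *lower* and *upper cells*, and their boundary values *labels*. The following facts are from [ASW, AS, WaWu, MSW].

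**(T1)** Cells are Jordan domains, and cells with the same label have disjoint closures. The cells of $\mathbb A_{m-2,m+2}$ form a CLE$_4$.

**(T2)** When $b-a=2$ the set is an *arc loop ensemble* (ALE), and its cells are the loops of a boundary conformal loop ensemble BCLE$_4$. Inside $O$ it is a locally finite union of disjoint open arcs with endpoints on $\partial O$. Each arc is a piece of an SLE$_4(\rho;-2-\rho)$ and separates a lower cell from an upper cell. Only finitely many cells exceed any given diameter. Each cell touches $\partial O$, in a set of zero harmonic measure seen from the cell.

**(T3)** If $m-a<2$, the lower cells of $\mathbb A_{a,b}$ that touch $\partial O$ are exactly the lower cells of $\mathbb A_{a,a+2}$. The symmetric statement holds for upper cells.

**(T4)** For a cell $D$ of an ALE, call the components of $O\setminus\overline D$ *beads*. Each bead has an *outer arc* on $\partial O$ and an *inner arc* on $\partial D$. Given $D$, the restrictions of $\Phi$ to $D$ and to the beads are independent GFFs with the corresponding boundary values. Level lines running inside a bead are determined by the field in that bead.

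### 2.2 The uniform exploration

In the uniform exploration of Werner and Wu [WW], loops appear in each unexplored component $D$ with intensity $dt\,M_D$. Here $M_D$ is the conformal image of the SLE$_4$ bubble measure $M$ with uniformly distributed root. We normalize time so that a given point is surrounded at rate $1/2$, and we identify each loop with its interior.

The exploration can be realized as a function of a zero-boundary GFF $\Phi$ in $\mathbb D$ [WaWu, AS]. The set explored by time $t$ is then a thin local set. The unexplored components have label $-t$, and a loop found at time $s$ has label $2-s$. We repeat this inside every loop, adding labels, and call the successive rounds *generations*. The nested exploration and $\Phi$ determine each other.

One obtains $\mathbb A_{-t,2}$ by completing the exploration at time $t$ with a two-valued set inside each loop. So the unexplored components at time $t$ are lower cells of $\mathbb A_{-t,2}$, and have disjoint closures. Since loops do not touch $\partial\mathbb D$, (T3) gives, for $t<2$:

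$$\text{the components at time $t$ that touch $\partial\mathbb D$ are the lower cells of }\mathbb A_{-t,2-t}.\tag{2.1}$$

A given point lies in such a cell with probability $1-t/2$, and is unexplored with probability $e^{-t/2}$. The difference is $O(t^2)$. Write $D_t$ for the unexplored component containing a fixed point, as long as there is one. Summing over steps of length $r$, we get for fixed $T$

$$\mathbb P\big(D_{kr}\text{ exists and does not touch }\partial D_{(k-1)r}\text{ for some }kr\le T\big)=O(r).\tag{2.2}$$

### 2.3 The critical disk and the Brownian excursion

Let $(\mathbb D,h)$ be a critical quantum disk of boundary length one [AHPS, Definition 4.3], with area measure $\mu$ and length measure $\nu$. A *decorated disk* is such a surface, possibly rescaled, with a root sampled from $\nu$ and an independent GFF $\Phi$. Its law is invariant under reflection and under moving the root by a fixed length. The length of an SLE$_4$-type arc is the same from both sides [HP].

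The space-filling order is given by independent fair coins, one at each branch point. We use two facts from [AHPS, Theorem 5.5 and Section 5.2.2], [AdS] and [Kam, Section 1.3].

**(X1)** Along each branch, the length $L_t=\nu(\partial D_t)$ has a positive càdlàg version. Each jump is of exactly one of two kinds. Either a loop is found and $L$ increases by its length, or the domain splits into two pieces whose lengths add up to $L_{t-}$.

**(X2)** The quantum natural distance along a branch is continuous and increasing in $t$. It is a constant times $\lim_{\delta\to0}\delta\,\#\{s\le t:|\Delta L_s|\in(\delta/2,\delta)\}$. The domains at distance $a$ correspond to the excursions of $A$ above $a$. Their lengths are the absolute increments of $B$, and their areas are the durations. Conversely, $X$ is a function of the tree of lengths and the coins.

## 3 Rigidity of the uniform exploration

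Let $\mathcal T$ consist of $\mathbb D$, all loops, and all unexplored components, of any generation, whose label is an integer. Almost surely no loop has an integer label.

An *isomorphism* between two explorations is a pair of bijections with the following properties. The first, $T\mapsto T'$, goes from $\mathcal T$ to $\mathcal T'$ and preserves labels and inclusions. The second, $\psi$, goes from $\bigcup\partial T$ to $\bigcup\partial T'$ and restricts to an orientation-preserving homeomorphism $\partial T\to\partial T'$ for each $T$. No further continuity is assumed.

We compare the exploration with the *nested ALE*. Set $\mathcal A_0=\{\mathbb D\}$. Obtain $\mathcal A_{n+1}$ by drawing $\mathbb A_{m-1,m+1}(O)$ in each $O\in\mathcal A_n$, where $m$ is the label of $O$.

**Theorem 3.1.** *Let $\Phi,\Phi'$ be two GFFs, coupled in any way. Almost surely, for every isomorphism between their explorations there is a conformal automorphism $\varphi$ of $\mathbb D$ with $\Phi'=\Phi\circ\varphi^{-1}$. It agrees with $\psi$ on the boundary of every cell of the nested ALE.*

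We first prove the corresponding statement for the nested ALE.

**Proposition 3.2.** *In the same setting, almost surely every orientation-preserving homeomorphism of $\overline{\mathbb D}$ that maps $\mathcal A_n$ onto $\mathcal A'_n$ for all $n$ is conformal.*

### 3.1 Diameters of cells

Write $|\cdot|$ for Lebesgue measure and $\operatorname{CR}$ for conformal radius.

**Lemma 3.3.** *For a CLE$_4$ in a bounded simply connected domain $P$, put $J_P=\int_P\operatorname{CR}(z;P)^2dz$. Then*
$$\mathbb E\sum_\ell\operatorname{diam}(\ell)^4\le CJ_P,\qquad \sum_\ell\operatorname{diam}(\ell)^2\le C|P|+N_P,$$
*where $\mathbb EN_P=0$, $\mathbb EN_P^2\le CJ_P$, and $C$ is universal.*

*Proof.* Write $M=\int M_y\,dy$, where $y$ is the root. The standard estimates [SW, AK] bound the $M_y$-mass of bubbles of diameter at least $R$ by $C/R$. For $x\in\partial\mathbb D$ with $|x-y|\ge2s$, they bound the mass of bubbles meeting $B(x,s)$ by $Cs/|x-y|^2$. Splitting the integral over $y$ at $|x-y|=2\sqrt{sR}$ gives, for $s\le R$,
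$$M\big(\operatorname{diam}\ell\ge R,\ \ell\cap B(x,s)\ne\emptyset\big)\le C\sqrt{s/R}.\tag{3.1}$$

Let $f:\mathbb D\to D$ be conformal. For a dyadic arc $I$ of level $k$, let $Q_I$ be the Carleson box over $I$, of height $2^{-k}$. Put $\delta_I=2^{-k}|f'(z_I)|$, where $z_I$ is the midpoint of the inner side of $Q_I$.

A bubble of diameter about $2^{-k}$ lies in boundedly many adjacent boxes of level $k$. Each of its points is reached from one of these by a descending chain of boxes, all of which meet the bubble. Koebe's theorem and Hölder's inequality give, for $p\in\{2,4\}$,
$$\operatorname{diam}f(\ell)^p\le C\sum_{j\ge0}(1+j)^p\sum_{I\text{ of level }k+j}\delta_I^p\,\mathbf 1_{\{Q_I\cap\ell\ne\emptyset\}}.$$
By (3.1), a fixed $I$ occurs with a given $j$ for a set of bubbles of mass at most $C2^{-j/2}$. Hence
$$\int\operatorname{diam}(\ell)^p\,M_D(d\ell)\le C\sum_I\delta_I^p\le C\int_D\operatorname{CR}(z;D)^{p-2}dz.\tag{3.2}$$

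Now generate the CLE by the uniform exploration. A point is unexplored at time $t$ with probability $e^{-t/2}$, so (3.2) with $p=4$ gives the first bound.

For the second, note that $\int|\ell|\,M_D(d\ell)=|D|/2$. By (3.2), if $C$ is large then the sum of $\operatorname{diam}(\ell)^2-C|\ell|$ over the loops found by time $t$ has a nonincreasing compensator. Let $N_P$ be the terminal value of its martingale part. Its variance is at most a constant times $\mathbb E\sum\operatorname{diam}(\ell)^4$. ∎

**Lemma 3.4.** *We have $\mathbb E\sum_{O\in\mathcal A_n}\operatorname{diam}(O)^4\to0$. Moreover, there is a constant $C_0$ such that, for every open set $V$, the sum of $\operatorname{diam}(O)^2$ over the cells $O\in\mathcal A_n$ whose grandparent lies in $V$ is at most $C_0|V|+o(1)$ in probability.*

*Proof.* Divide $\mathcal A_n$ into two families, according to whether the last two label increments agree. The cells for which they agree are CLE$_4$ loops of their grandparent, by (T1) and uniqueness of two-valued sets. So Lemma 3.3 applies to this family.

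Given $\mathcal A_{n-2}$, the errors $N_P$ are independent and centered. Also $\mathbb E\sum_{P\in\mathcal A_{n-2}}J_P\to0$, because $-\log\operatorname{CR}$ around a fixed point is a random walk with positive increments. This proves both claims for the first family.

Reflecting $\Phi$ about the label inside each cell of $\mathcal A_{n-1}$ preserves its law and exchanges the two families. So the claims hold for the second family too. ∎

### 3.2 Proof of Proposition 3.2

Choose a subsequence of $n$ along which Lemma 3.4 holds almost surely, for both fields and all finite unions $V$ of rational open squares. Let $\varphi$ be a homeomorphism as in the statement.

*Step 1: $\varphi$ is quasiconformal.* Let $Q=[x_1,x_2]\times[y_1,y_2]\subset\mathbb D$, and let $H_y$ be its horizontal section at height $y$.

Let $\alpha$ be a compact subarc of an arc of the nested ALE. Both $\alpha$ and $\varphi(\alpha)$ have finite $7/4$-variation, since this is true of SLE$_4$ [Wer]. Cut $\alpha$ into small pieces $\alpha_i$. Then
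$$\int\sum_{i:\,\alpha_i\cap H_y\ne\emptyset}\operatorname{diam}\varphi(\alpha_i)\,dy\le\Big(\sum\operatorname{diam}(\alpha_i)^2\Big)^{1/2}\Big(\sum\operatorname{diam}\varphi(\alpha_i)^2\Big)^{1/2},$$
which tends to zero with the mesh. So $\varphi(\alpha\cap H_y)$ has zero length for almost every $y$.

The cells of $\mathcal A_n$ and countably many such subarcs cover $\mathbb D$. Since $\varphi(H_y)$ is connected,
$$\int_{y_1}^{y_2}|\varphi(x_2+iy)-\varphi(x_1+iy)|\,dy\le\sum_{O\in\mathcal A_n,\ O\cap Q\ne\emptyset}\operatorname{diam}O\cdot\operatorname{diam}\varphi(O).$$
Apply Cauchy–Schwarz and Lemma 3.4 to neighbourhoods of $Q$ and $\varphi(Q)$. The left side is then at most $C_0|Q|^{1/2}|\varphi(Q)|^{1/2}$.

Summing over a fine grid of squares gives $|\int\varphi\,\partial_x\chi|\le2C_0\|\chi\|_2|\varphi(V)|^{1/2}$ for every test function $\chi$ supported in an open set $V$. The same holds for $\partial_y$. Hence $\varphi\in W^{1,2}$ and $\int_V|D\varphi|^2\le C|\varphi(V)|$. Lebesgue differentiation gives $|D\varphi|^2\le C\det D\varphi$ almost everywhere.

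*Step 2: cells are isotropic on average.* For a bounded set $E$, let $w_\theta$ be its width in direction $\theta$, and put
$$W_\theta(E)=\frac{w_\theta-w_{\theta+\pi/2}}{w_\theta+w_{\theta+\pi/2}}.$$
Let $O_k\in\mathcal A_k$ be the cell containing a fixed point $z$. We claim that almost surely, for all $\theta$,
$$\frac1n\sum_{k\le n}W_\theta(O_k)\to0,\qquad\liminf_n\frac1n\sum_{k\le n}\big(1-W_\theta(O_k)^2\big)>0.\tag{3.3}$$

Up to a fixed Möbius map, $O_k=f_1\circ\dots\circ f_k(\mathbb D)$. The $f_i$ are i.i.d. conformal maps with $f_i(0)=0$ and $f_i'(0)>0$, and their law is invariant under conjugation by rotations.

For fixed $j$, the sets $V_k=f_{k-j+1}\circ\dots\circ f_k(\mathbb D)$ form a stationary $j$-dependent sequence with $\mathbb EW_\theta(V_k)=0$. By Koebe's theorem, $|W_\theta(O_k)-W_\theta(V_k)|\le C\operatorname{diam}V_k$. By Lemma 3.4, $\mathbb E\operatorname{diam}V_k\to0$ as $j\to\infty$. The law of large numbers and equicontinuity in $\theta$ give the first claim.

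For suitable $j$ and $c>0$, the event $B(0,c)\subset V_k\subset B(0,1/2)$ has positive probability. On it, $|W_\theta(O_k)|$ is bounded away from $1$ by Koebe's theorem. This gives the second claim.

*Step 3: conclusion.* Quasiconformal maps and their inverses preserve null sets. So at almost every $z$, the derivative $D\varphi(z)$ exists and is invertible, and (3.3) holds both for $\Phi$ at $z$ and for $\Phi'$ at $\varphi(z)$.

Let $s_1\ge s_2$ be the singular values of $D\varphi(z)$, and put $\tau=(s_1-s_2)/(s_1+s_2)$. Let $\theta,\theta'$ be the principal directions in the source and the target. With $W=W_\theta(O_k)$,
$$W_{\theta'}(\varphi(O_k))=\frac{W+\tau}{1+\tau W}+o(1)\ge W+\frac\tau2(1-W^2)+o(1).$$
Averaging over $k$ and using (3.3) forces $\tau=0$. So $\varphi$ is $1$-quasiconformal, and hence conformal. ∎

### 3.3 Proof of Theorem 3.1

Call two labelled Jordan domains $O,O'$ *matched* if they have the same label and $\psi$ restricts to an orientation-preserving homeomorphism $\partial O\to\partial O'$. We use the following observation.

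$(*)$ *Suppose that $O,O'$ are matched, and that the cells of one sign in an ALE of $O$ are matched bijectively with those in an ALE of $O'$. Then so are the cells of the other sign, and $\psi$ extends to a homeomorphism $\overline O\to\overline{O'}$ taking cells to cells.*

Indeed, every arc lies on a cell of the given sign. So $\psi$ maps arcs to arcs and respects their endpoints. It is continuous on the ALE because the diameters of the cells tend to zero on both sides. The cells are the gaps of the chord diagram formed by the endpoints, so they correspond. We extend $\psi$ into each cell by the Schoenflies theorem.

*Step 1: caps.* Let $T\in\mathcal T$ have label $m$, and let $a\in(m-2,m)$ be an integer. By (2.1), the lower cells of $\mathbb A_{a,a+2}(T)$ are the elements of $\mathcal T$ inside $T$ that have label $a$ and touch $\partial T$. They are therefore matched. We call the upper cells *caps* of $T$. They are matched by $(*)$.

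*Step 2: two-valued sets.* Let $T\in\mathcal T$ have label in $(a,b)$, where $a$ is an integer and $b=a+3$. We claim that the lower cells of $\mathbb A_{a,b}(T)$ belong to $\mathcal T$, that its upper cells are caps, and that both are matched with those of $\mathbb A_{a,b}(T')$.

Starting from $T$, apply the following rule in every cell whose label $m$ lies in $(a,b)$.

- If $m>b-2$, draw $\mathbb A_{b-2,b}$. This produces caps of label $b$ and elements of $\mathcal T$ of label $b-2$.
- If $m\le b-2$, run the exploration until the label reaches $a$. This produces the maximal elements of $\mathcal T$ strictly inside the cell that are loops or have label $a$. The loops have labels in $(a,b)$.

Each point reaches label $a$ or $b$ after finitely many rounds. The result is a thin local set with values $a,b$, so it equals $\mathbb A_{a,b}(T)$. The rule is preserved by isomorphisms, which proves the claim.

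*Step 3: the nested ALE.* We show by induction that each cell $O$ of the nested ALE is matched with a cell of the nested ALE of $\Phi'$. We carry along a pair $(T,a)$ as in Step 2 such that, with $\mathbb A=\mathbb A_{a,a+3}(T)$:

- $O\subset T$ has label $a+1$ or $a+2$, and $\mathbb A$ restricts to $\mathbb A_{a,a+3}(O)$;
- either $O=T$, or $O$ is a cell of an already matched ALE whose cells of the opposite sign are cells of $\mathbb A$.

For $O=\mathbb D$ take $(\mathbb D,-1)$. Call a child of $O$ *terminal* if its label is $a$ or $a+3$. The terminal children are the children of one sign. By (T3), they are the cells of $\mathbb A$ with that label that lie in $O$ and touch $\partial O$. If $O=T$, they are matched by Step 2.

Suppose that $O\ne T$, and consider the open arcs of $\partial O$ in the ALE of the second bullet. Across each arc lies a cell of $\mathbb A$, whose label differs from that of the terminal children. We claim that the terminal children are exactly the cells of $\mathbb A$ with their label that touch one of these arcs.

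Such a cell must lie in $O$, since a neighbourhood of a point of the arc contains only the arc and its two adjacent cells. Conversely, the complement of these arcs in $\partial O$ has zero harmonic measure. By conformal invariance, it almost surely contains none of the countably many arc endpoints of the next ALE in $O$. So every child touches one of the open arcs.

This description is preserved by $\psi$. The terminal children are thus matched by Step 2, and the other children by $(*)$.

It remains to assign pairs to the children. A nonterminal child keeps $(T,a)$. A terminal child $T_1$ of label $a$ belongs to $\mathcal T$ and receives $(T_1,a-1)$. A terminal child of label $a+3$ is a cap of some $T_1\in\mathcal T$ and receives $(T_1,a+1)$. The two bullets hold in each case by uniqueness of two-valued sets.

*Step 4: conclusion.* Repeated use of $(*)$ gives homeomorphisms $\varphi_n$ that take $\mathcal A_n$ to $\mathcal A'_n$, with $\varphi_{n+1}=\varphi_n$ outside the cells of $\mathcal A_n$. By Lemma 3.4, they and their inverses converge uniformly. The limit $\varphi$ is conformal by Proposition 3.2. It preserves labels, and $\Phi$ is the limit of the label functions of $\mathcal A_n$. Hence $\Phi'=\Phi\circ\varphi^{-1}$. ∎

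## 4 Cutting a critical disk along an arc loop ensemble

### 4.1 Necklaces

Fix $r\in(0,2)$ and put $\alpha=1-r/2$. On the strip $\mathbb R\times(0,\pi)$, consider the sum of three terms:

- the lateral part of a free-boundary GFF;
- a function $Y$ of the horizontal coordinate, where $(Y_t)_{t\ge0}$ and $(Y_{-t})_{t\ge0}$ are independent copies of $B_{2t}-\alpha t$ conditioned to stay negative, with $B$ here a standard Brownian motion;
- a constant $c$, sampled from $e^{-\alpha c}dc$.

This is the critical two-pointed disk of weight $4-r$. We call its two sides outer and inner, and write $x,x'$ for their lengths. We decorate it by an independent GFF with boundary values $0$ and $2-r$ on these sides.

Let $\Pi_r$ be the resulting measure, normalized so that $x$ has intensity $\frac r2x^{-1-\alpha}dx$. The length $x'$ has the same intensity. By scaling, $\Pi_r$ is the product of the intensity of $x$ and a probability law for the bead rescaled to outer length one.

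Sample a Poisson process of beads with intensity $\Pi_r\otimes du$, $u\in\mathbb R/\mathbb Z$, and concatenate them in cyclic order. Rescale so that the total outer length is one, and choose a uniform outer root. We call the result a *necklace*. Write $\mathcal N_r$ for its law and $y$ for its total inner length.

**Proposition 4.1.** *Draw $\mathbb A_{-r,2-r}$ on a decorated disk of length one. For a lower cell $D$, let $N(D)$ be its necklace of beads. Root $D$ at any boundary point that is a function of $N(D)$. There is $c_r\in(0,\infty)$ such that, for all measurable $G\ge0$,*
$$\mathbb E\sum_DG(N(D),D)=c_r\int y^{-2}\,\mathbb E[G(N,\mathbf D_y)]\,\mathcal N_r(dN),\tag{4.1}$$
*where $\mathbf D_y$ is a decorated disk of length $y$ and label $-r$.*

Replacing $\Phi$ by $-\Phi$ gives the same statement for upper cells.

The *diagram* of the ALE records the positions of the arc endpoints and the lengths of the arcs, both in quantum length. By (T4), the diagram and all the cells other than $D$ are functions of $N(D)$. So Proposition 4.1 has the following consequence.

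**Corollary 4.2.** *Given the diagram, the cells, rooted at points determined by the diagram, are independent decorated disks with the prescribed lengths.*

### 4.2 Proof of Proposition 4.1

**Lemma 4.3.** *As $\kappa\uparrow4$, the BCLE$_\kappa(r-2)$ loop around a fixed point converges in law, uniformly up to reparametrization. The convergence holds jointly with its type and with the boundaries and endpoints of the beads around any finitely many fixed points.*

*Proof.* The loop is built from finitely many chordal SLE$_\kappa(\rho_-;\rho_+)$ curves, each drawn in a pocket cut off by the previous ones [MSW]. Their weights converge to limits above $-2$, and their driving functions converge [Leh, Section 2].

Uniform convergence of the curves follows from the criterion of [KS], applied as in the proof of Theorem 1.10 there. For curves from $0$ to $\infty$ in $\mathbb H$, one needs the probability of hitting $B(\pm1,\varepsilon)$ to be at most $1/2$ for small $\varepsilon$. The bound must be uniform in $\kappa$ near $4$ and in the positions of the force points. This is the usual boundary estimate for SLE$_\kappa(\rho)$ [MW].

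On a side that the limiting curve touches, the weights stay in a compact subinterval of $(-2,\kappa/2-2)$. A curve within distance $\delta$ of that side then has a uniformly positive chance to touch it at each dyadic scale between $\delta$ and $\sqrt\delta$. So the contact points converge, and with them the boundaries of the pockets. By Radó's theorem, the uniformizing maps of the pockets converge on the closed disk, and we can iterate. ∎

*Proof of Proposition 4.1.* Take $\gamma<2$ close to $2$ and $\kappa=\gamma^2$. Let $\mathcal N^\gamma$ be the necklace law built from $\gamma$-quantum disks of weight $\gamma^2-r$. Its stable index is $1-2r/\gamma^2$.

We start from [LSYZ, Theorem 4.1]. Take a quantum disk with an area-typical point, and restrict to the event that the BCLE$_\kappa(r-2)$ loop around this point is a true loop. The theorem says that this configuration is the uniform welding of a pinched annulus of weight $r$ and a quantum disk with an area-typical point.

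The pinched annulus is a cyclic Poisson chain of disks of weight $\gamma^2-r$, on a circle whose length $T$ is sampled from $dT/T$. By scaling, its restriction to outer length one is a multiple of $\mathcal N^\gamma$. The disk measure gives length $y$ the weight $y^{-2-4/\gamma^2}$, and uniform welding contributes a factor $y$. Forgetting the marked point, we obtain (4.1) for $\gamma<2$, without $\Phi$, with weight $c_\gamma y^{-1-4/\gamma^2}$.

Normalize the LQG measures as in [AHPS, Section 4.1], and weight both sides by $\mu(D)/\mu(\mathbb D)$. The left side becomes the law of the configuration around an area-typical point, restricted to true loops. By [AHPS, Lemma 4.5], Lemma 4.3 and independence, the field, its measures and the curves converge jointly. The total mass tends to $1-r/2$.

On the right side, the disk converges with its measures by the same lemma of [AHPS]. The proof of that lemma also applies to beads, for which only the horizontal drift changes. Before the constant $c$ is added, their lengths and areas have uniformly bounded moments of each order $p<1$. The stable index stays away from $1$. Hence the Poisson processes of beads converge, together with their total lengths and areas.

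No mass escapes to $y=0$. Indeed, on $\{\mu(\mathbb D)\ge\delta\}$ the weight is at most $(\mu(D)/\delta)^p$, and $\mathbb E[\mu(D)^p\mid y]\le Cy^{2p}$. Also $\mathcal N^\gamma(y<\varepsilon)\le C\varepsilon^{\alpha/2}$, and we may take $p$ close to $1$. Comparing total masses shows that $c_\gamma$ converges to some $c_r\in(0,\infty)$.

Take a joint subsequential limit of both descriptions, with almost sure convergence. Sample an area-typical point in $D$ and in each bead. These points converge to points of the limiting cell and beads, since the limiting curve has zero area. Every limiting bead arises in this way, since it has positive area.

By Lemma 4.3 and Radó's theorem, the uniformizing maps centered at these points converge on the closed disk, together with the bead endpoints. So the marked surfaces cut out in the limit are the limits of the surfaces on the right side, in the same cyclic order. The position of the outer root also passes to the limit, because $\nu$ converges weakly and has no atoms. Removing the weight and adding $\Phi$ by (T4) gives (4.1). ∎

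### 4.3 Thin necklaces

When $r$ is small, a large bead has only one long side.

**Lemma 4.4.** *For each $\delta>0$, we have $\Pi_r(x>\delta,\ x'>\delta)=o(r)$ as $r\to0$.*

*Proof.* Let $\nu^-,\nu^+$ be the two side lengths before $c$ is added. By scaling,
$$\frac{\Pi_r(x>\delta,\ x'>\delta)}{\Pi_r(x>\delta)}=\frac{\mathbb E(\nu^-\wedge\nu^+)^\alpha}{\mathbb E(\nu^-)^\alpha}.$$
The denominator on the right tends to infinity as $\alpha\uparrow1$, because critical chaos has infinite mean. It remains to bound the numerator.

Let $a_j=\sup_{[j,j+1]}e^Y$, and let $b_j^\pm$ be the masses that the lateral field gives to the two copies of $[j,j+1]$. The numerator is at most
$$\sum_{j,k}\mathbb E(a_ja_k)^{\alpha/2}\;\mathbb E(b_j^-b_k^+)^{\alpha/2}.$$
Since $Y\le0$ and $Y$ is dominated by the unconditioned process, $\mathbb Ea_j^\alpha\le\mathbb Ea_j^{\alpha/2}\le Ce^{-\alpha^2|j|/4}$.

The covariance of the lateral field between the two boundary lines, at horizontal distance $t$, is $-2\log(1+e^{-|t|})\le0$. The function $(uv)^{\alpha/2}$ has positive mixed derivative. So Kahane's interpolation, applied to subcritical approximations, gives $\mathbb E(b_j^-b_k^+)^{\alpha/2}\le C$. Here we use that the approximating masses have uniformly bounded moments of order $1/2$. Cauchy–Schwarz now bounds the sum uniformly as $\alpha\uparrow1$. ∎

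## 5 The angles and the boundary flow

Until Section 5.5 we work in the first generation.

Fix $K\ge2$. The *spine* is the branch that never enters a loop and follows the longer piece at each splitting, with one exception: it tosses a fair coin if both pieces have at least $1/K$ of the length. For $K=2$ this is the locally largest branch.

By (X1), any branch stopped at a finite time is followed by the spine with positive probability once $K$ is large. So it suffices to prove almost sure statements along the spine. Constants may depend on $K$. From now on $D_t$ and $L_t$ refer to the spine.

### 5.1 One step of the exploration

At *level* $n$ we use steps of duration $r=2^{-n}$. Call step $k$ *good* if $D_{kr}$ touches $\partial D_{(k-1)r}$.

Consider a lower cell $D$ of the first step. By (T4), the intermediate curves on the branch to $D$ and their lengths are functions of $N(D)$. So is the probability that the spine reaches $D$. By Proposition 4.1, the steps are therefore i.i.d. up to scaling until the first bad one. Their law is invariant under reflection and under moving the root.

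The spine up to a time in its lifetime is the branch towards some rational point. So (2.2) shows that, as $n\to\infty$, there is no bad step before that time with high probability. It follows that $\log L$ is a Lévy process, possibly killed. It is not killed, since the spine cannot end while $L$ has a positive left limit. Consequently, a step is bad with probability $o(r)$. We discard bad steps below, which changes none of the estimates.

Parametrize each $\partial D_{kr}$ counterclockwise by $\mathbb R/\mathbb Z$, proportionally to length. For a good step, let $\hat x_i,\hat x_i'$ be the fractions of the outer and inner boundary taken up by bead $i$. Put $y=L_{kr}/L_{(k-1)r}$.

Let $F_k:\partial D_{(k-1)r}\to\partial D_{kr}$ be the homeomorphism that fixes the contact points and maps each outer arc affinely onto its inner arc. The *level-$n$ base points* are the successive images of the root under these maps. Using them as origins, we lift $F_k$ to an increasing map of $\mathbb R$ with $F_k(0)=0$. Rotation invariance gives $\mathbb EF_k(x)=x$.

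We compare $F_k$ with a *sawtooth* $S_{y,u}$. For $y<1$, this map collapses the arc $[u,u+1-y]$ to a point. For $y>1$, it opens an arc of length $1-1/y$ at $u$. Elsewhere it has slope $1/y$, and we normalize it to fix $0$. If $u$ is uniform, then $S_{y,u}(x+z)-S_{y,u}(x)$ has mean $z$ and variance at most
$$C\,(|y-1|^2\wedge1)\,(|z|\wedge1).\tag{5.1}$$

Let $u$ be the initial point of the outer arc of the bead that maximizes $\hat x_i+\hat x_i'$. Put $F_k^\varepsilon=S_{y,u}$ if $|y-1|>\varepsilon$, and let $F_k^\varepsilon$ be the identity otherwise.

**Lemma 5.1.** *As $r\to0$:*

*(a) $\mathbb E\sum_i\hat x_i(\hat x_i')^2=o(r)$.*

*(b) $\sup_x\mathbb E|F_k(x)-F_k^\varepsilon(x)|^2\le C\varepsilon r+o(r)$ for each fixed small $\varepsilon$.*

*(c) For $y>1-1/K$, the process $L$ is multiplied by a factor in $dy$ at rate $\frac12y^{-2}(y-1)^{-2}dy$.*

*Proof.* We first work under $\mathcal N_r$, with the Poisson process before rescaling. Call a bead *large* if $x\vee x'>\varepsilon$. The probability of one large bead is $O(r/\varepsilon)$, and the probability of two is $o(r)$.

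Let $\Sigma(u),\Sigma'(u)$ be the sums of $x,x'$ over the remaining beads with index at most $u$. The totals $\Sigma(1),\Sigma'(1)$ have the same mean, which tends to $1$, and variance at most $C\varepsilon r$. By the lower-tail bound for Poisson sums, both exceed $1/2$ outside an event of probability $o(r)$. Doob's inequality gives
$$\mathbb E\sup_u|\Sigma(u)-u\Sigma(1)|^2\le C\varepsilon r,$$
and likewise for $\Sigma'$.

For (a), it suffices to bound $\int(x\wedge1)(x'\wedge1)^2d\Pi_r$. The beads with $x\wedge x'\le\delta$ contribute at most $C\delta r$. The others contribute $o(r)$ by Lemma 4.4. Now let $\delta\to0$.

For (b), rotation invariance lets us bound the $L^2[0,1]$ distance modulo additive constants instead. If there is no large bead, the displayed estimates show that both maps are within $C\varepsilon r$ of the identity in mean square.

Given exactly one large bead, Lemma 4.4 shows that one of its side lengths tends to zero in probability. The remaining beads contribute asymptotically linear partial sums. So $F_k$ is asymptotic to $S_{y,u}$. When $|y-1|\le\varepsilon$, replacing this sawtooth by the identity costs $C\varepsilon^2$, on an event of probability $O(r/\varepsilon)$. This proves (b) under $\mathcal N_r$.

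The same description gives $r^{-1}\mathcal N_r(dy)\to\frac12(y-1)^{-2}dy$ away from $y=1$. Indeed, a bead with side lengths $(0,s)$ gives $y=1+s$, and one with side lengths $(s,0)$ gives $y=1/(1+s)$.

We now pass to the spine. Call a cell *central* if all the outer arcs of its beads are shorter than $1/2$. There is at most one central cell, since two distinct cells have beads whose outer arcs together cover the circle. Under $\mathcal N_r$, with probability tending to one, all outer arcs are short and $y$ is close to $1$. So (4.1) gives $\limsup c_r\le1$.

The law of a step is therefore at most $C\mathcal N_r$ on $\{y\ge1/(2K)\}$. The complement has probability $o(r)$, because $L$ has no jump with factor below $1/K$. This proves (a) and (b).

For (c), take $K=2$. Outside an event of probability $o(r)$, an outer arc of length at least $1/2$ forces $y\le1/2+\delta$. The latter has probability at most $(C\delta+o(1))r$. So $D_r$ is the central cell with probability $1-o(r)$.

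By uniqueness of that cell, the law of the step differs by $o(r)$ in total variation from $c_ry^{-2}\mathcal N_r$ restricted to central necklaces. In particular $c_r\to1$, and the jump rate is as claimed for all $y>1/2$. Changing $K$ does not affect the jumps with $y>1-1/K$. ∎

By (c), the number of jumps of $L$ with size in $(\delta/2,\delta)$ up to time $t$ has compensator $(1+o(1))\delta^{-1}\int_0^tL_s\,ds$. With (X2), this gives the following relation between the two clocks, which was predicted in [AHPS, Section 5.2.3].

**Corollary 5.2.** *The quantum natural distance at time $t$ is a deterministic constant times $\int_0^tL_s\,ds$. In particular, $X$ determines the exploration times and the labels.*

### 5.2 Definition of the angles

**Lemma 5.3.** *Let $Z_0=0$ and $Z_k=Z_{k-1}+\Delta_k+e_k$, for $k\le T/r$, be adapted. Suppose that $Z_{k-1}+\Delta_k$ never has the opposite sign to $Z_{k-1}$. Suppose also that $\Delta_k$ and $e_k$ have conditional mean zero, and conditional second moments at most $Cr(|Z_{k-1}|\wedge1)$ and $\delta r$ respectively. Then $\max_k|Z_k|\to0$ in probability as $\delta\to0$, uniformly in $r$.*

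*Proof.* Given $a>0$, choose an even convex $C^2$ function $\chi$ with $|z|-a\le\chi(z)\le|z|$ and $\chi''(z)\le\min(a/|z|,C_a)$. By the sign condition, $|Z+s\Delta|\ge(1-s)|Z|$ for $s\in[0,1]$. Taylor's formula then gives
$$\chi(Z+\Delta)-\chi(Z)-\chi'(Z)\Delta\le a\Delta^2/|Z|.$$
Adding $e$ increases the conditional expectation by at most $\mathbb E[(\chi'(Z+\Delta)-\chi'(Z))e]+C_a\mathbb Ee^2$. Summing over the steps,
$$\mathbb E|Z_{\lfloor T/r\rfloor}|\le a+T\big(Ca+C_a\sqrt{C\delta}+C_a\delta\big).$$
Let $\delta\to0$ and then $a\to0$, and apply Doob's inequality to the martingale $Z$. ∎

For a jump $b$ of $L$, let $U_b^n$ be the position $u$ in the level-$n$ step that contains $b$. At a splitting, we use the branch that follows the longer piece.

**Proposition 5.4.** *The base points converge in probability at each dyadic time, and $U_b^n$ converges in probability to a limit $U_b$. Given the first-generation tree of lengths, the $U_b$ are independent and uniform.*

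*Proof.* Let $m>n$. Write $G_k$ for the composition of the level-$m$ maps within the $k$th level-$n$ step, in level-$n$ coordinates. It agrees with $F_k$ at the contact points, so $|G_k-F_k|\le\hat x_i'$ on outer arc $i$. By rotation invariance and Lemma 5.1(a),
$$\mathbb E|G_k(x)-F_k(x)|^2=o(r),\tag{5.2}$$
uniformly in $m$ and $x$. By reflection invariance, the difference has mean zero.

The coordinate $Z_k$ of the level-$m$ base point satisfies $Z_k=G_k(Z_{k-1})$. Apply Lemma 5.3 with $\Delta_k=F_k^\varepsilon(Z_{k-1})-Z_{k-1}$. Its hypotheses follow from (5.1), (5.2) and Lemma 5.1(b). Letting $n\to\infty$ and then $\varepsilon\to0$ shows that the base points are Cauchy in probability.

Now condition on step $k$ containing a jump of at least a fixed size, which has probability of order $r$. By (5.2) and the proof of Lemma 5.1, $G_k$ is close in $L^2$ to the sawtooth at $U_b^n$.

On the other hand, the level-$m$ steps before and after the jump move any given point by $O(\sqrt r)$ in $L^2$. By monotonicity, their compositions are uniformly close to the identity. So $G_k$ is also close, modulo constants, to the sawtooth at $U_b^m+Z_{k-1}$. A nontrivial sawtooth determines its position continuously, so $U_b^n$ is Cauchy.

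For the last claim, iterate the ALE step of duration $r$ in all lower cells, with base points defined as above. By Corollary 4.2, given all the unrooted diagrams, the base points in the different cells are independent and uniform. Any finitely many jumps lie in distinct steps with high probability, and each $U_b^n$ is a shift of the base point position in its step.

By (2.2), the tree of lengths and the steps containing these jumps are limits in probability of functions of the unrooted diagrams. The claim follows by letting $n\to\infty$. ∎

Suppose that the spine follows the shorter piece at $b$, and that this piece has fraction $s$ of the length. Each of the two pieces lies in a bead of the other, so their collapsed arcs are asymptotically complementary. The limiting position of the sawtooth is then $U_b+s$.

### 5.3 The flow

From now on, coordinates on $\partial D_t$ are measured from the limiting base point.

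**Proposition 5.5.** *For dyadic $s<t$ and each $x$, the composition of the maps $F_k$ between times $s$ and $t$, evaluated at $x$, converges in probability to a limit $R_{s,t}(x)$. This limit is nondecreasing in $x$ and is a function of $(L,U)$. If $t-s\le1$, then*
$$\mathbb P\big(R_{s,t}(x+z)>R_{s,t}(x)\big)\le Cz^{(t-s)/2},\qquad0<z<1.\tag{5.3}$$

*Proof.* Let $R^\varepsilon_{s,t}$ be the composition of the finitely many sawteeth given by the jumps in $(s,t]$ with $|y-1|>\varepsilon$ and their limiting positions. This is a function of $(L,U)$.

By Proposition 5.4, the composition of the $F_k^\varepsilon$ converges to $R_{s,t}^\varepsilon$ at each fixed $x$. Here we use that a trajectory almost surely avoids the uniformly placed discontinuities. By Lemmas 5.1(b) and 5.3, the compositions of the $F_k$ and of the $F_k^\varepsilon$ are close in probability as $n\to\infty$ and then $\varepsilon\to0$. So both converge to the same limit $R_{s,t}(x)=\lim_{\varepsilon\to0}R^\varepsilon_{s,t}(x)$.

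For (5.3), take $s=0$. The process $Z_u=R^\varepsilon_{0,u}(x+z)-R^\varepsilon_{0,u}(x)$ is a martingale and a jump Markov process in $[0,1]$. Let $\mathcal G$ be its generator. For $0<\theta\le3/4$ and $w\ge\varepsilon$, we claim that
$$\mathcal Gw^\theta\le\big(C-\tfrac12\log(1/w)\big)w^\theta.\tag{5.4}$$

Since the jumps have mean zero, we may subtract the linear term from each increment of $w^\theta$. By concavity, every jump then contributes a nonpositive amount. We keep only two kinds of jump, both with $\ell=|y-1|\in(w,1/K)$, and use the rates in Lemma 5.1(c).

- A collapsed arc covers the interval with probability $\ell-w$, and the contribution is then $-(1-\theta)w^\theta$. In total this gives at most $-(1-\theta)w^\theta(\frac12\log(1/w)-C)$.
- An arc opens inside the interval with probability $w$, and the new value is $(w+\ell)/(1+\ell)$. The contribution is at most $(2\ell)^\theta-\theta w^{\theta-1}\ell(1-w)/(1+\ell)$. In total this gives at most $Cw^\theta-\frac\theta2w^\theta\log(1/w)$.

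Adding these proves (5.4).

Fix $\theta_0\in(0,1/4]$ and put $\theta(u)=\theta_0+(t-u)/2$. The time derivative of $w^{\theta(u)}$ cancels the logarithm in (5.4). So $e^{-Cu}Z_u^{\theta(u)}$ is a supermartingale until $Z$ drops below $\varepsilon$. After that time we use Jensen's inequality. This gives
$$\mathbb EZ_t^{\theta_0}\le Cz^{\theta_0+t/2}+\varepsilon^{\theta_0},$$
with $C$ independent of $\theta_0$. Let $\varepsilon\to0$ and then $\theta_0\to0$. ∎

### 5.4 Contacts between unexplored domains

The *contact relation* of $D_s$ and $D_t$ is the set of pairs of coordinates that represent the same point of $\partial D_s\cap\partial D_t$. It lies in the completed graph of $R_{s,t}$. We must find it within that graph.

**Proposition 5.6.** *For dyadic $s<t$ with $t-s\le1$, on the event that $D_t$ touches $\partial D_s$, their contact relation is almost surely a fixed function of $R_{s,t}$.*

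*Proof.* By the Markov property we may take $s=0$. Write $R=R_{0,t}$ and $\alpha=1-t/2$. Let $\mathcal C$ be the contact set in outer coordinates.

For an interval $J$, let $N(\delta,J)$ be the number of intervals of length $\delta$ needed to cover $J\cap\operatorname{supp}(dR)$. Put
$$\mathfrak m(J)=\liminf_{\delta\to0}\delta^\alpha N(\delta,J).$$
We show that an open interval $J$ meets $\mathcal C$ if and only if $\mathfrak m(J)>0$.

On the event in question, the law of the necklace of $D_t$ is absolutely continuous with respect to $\mathcal N_t$. Every bead has positive inner length, so $\mathcal C\subset\operatorname{supp}(dR)$. If $J$ meets $\mathcal C$, it contains all the beads whose Poisson indices lie in some interval. The number of these with outer arc longer than $\delta$ is of order $\delta^{-\alpha}$. Hence $\mathfrak m(J)>0$.

For the converse, (5.3) gives $\mathbb EN(\delta,\mathbb R/\mathbb Z)\le C\delta^{-\alpha}$. So $\mathfrak m(\mathbb R/\mathbb Z)<\infty$ by Fatou's lemma.

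Fix a subsequence of levels along which the compositions converge almost surely at rational points. By (T4), their restriction to a bead, in length coordinates from its endpoint, is a function of the decorated bead. This function is covariant under scaling. The same is then true of the lower limit along the subsequence.

If $J_i$ is the open outer arc of bead $i$, we can therefore write $\mathfrak m(J_i)=\hat x_i^\alpha V_i$, where $V_i$ is a function of the rescaled bead. Under $\mathcal N_t$, the $V_i$ are i.i.d. and independent of the outer lengths, and $\sum_i\hat x_i^\alpha=\infty$. But the arcs $J_i$ have disjoint closures, so
$$\sum_i\hat x_i^\alpha V_i\le\mathfrak m(\mathbb R/\mathbb Z)<\infty.$$
This is possible only if $V_i=0$ almost surely. An interval that misses $\mathcal C$ lies in some $J_i$, so it has $\mathfrak m(J)=0$.

Thus $R$ determines $\mathcal C$. The contact relation is the closure of the set of pairs $(x,R(x))$ with $x\in\mathcal C$ not an endpoint of a bead. ∎

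A point of $\partial D_s\cap\partial D_t$ lies on all the intermediate boundaries. So the contact relation over any dyadic time interval is the composition of those of its level-$n$ steps. All these steps are good with probability tending to one. Hence $(L,U)$ determines the contact relation over every dyadic time interval.

### 5.5 Loops

We root each loop at the point where the exploration attaches it.

**Proposition 5.7.** *Given the first-generation lengths and angles, the rooted loops are independent decorated disks. Moreover, let $\ell$ be a loop found on the spine at time $\tau$, and let $t>\tau$ be dyadic. Then the contact relation of $\partial\ell$ and $\partial D_t$ is a function of $(L,U)$.*

*Proof.* Let $[s_n,t_n]$ be the level-$n$ step containing $\tau$. Let $\beta_n$ be the upper cell adjacent to the inner arc of its largest bead. We root $\beta_n$ at the initial point of this arc. With probability tending to one, $\beta_n$ agrees with a cell chosen as a function of the level-$n$ diagrams. So Corollary 4.2 applies to it, up to an error that vanishes in total variation.

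*Step 1: $\beta_n$ converges to $\ell$.* The length of $\partial\beta_n$ is bounded below in probability, and hence so is its area. The upper cells of this step lie in $D_{s_n}\setminus D_{t_n}$, whose area tends to $\mu(\ell)$ by (X2). One of them contains $\ell$. So $\ell\subset\beta_n$ with high probability, and $\mu(\beta_n\setminus\ell)\to0$. Since $\mu$ has full support, $\beta_n\to\ell$ in the Carathéodory sense.

*Step 2: the length measures converge.* Sample $z$ from $\mu|_\ell$. Map $\beta_n$ and $\ell$ to $\mathbb D$ by $g_n$ and $g$, sending $z$ to $0$, with a common uniformly random argument for the derivative. The transported fields converge in probability.

After we subtract $\log\nu(\partial\beta_n)$, the law of the $n$th field converges in total variation to a fixed law with boundary length one. The subtracted constants are tight, since $\mu(\beta_n)\to\mu(\ell)$. Any limit of them must therefore equal $\log\nu(\partial\ell)$.

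So the normalized fields converge in probability, and their laws converge in total variation. By Lusin's theorem, every measurable function of them converges in probability. In particular, the boundary measures do.

*Step 3: common boundary points converge.* Take two points $w_1,w_2\in\partial\ell\cap\partial D_{t'}$, for some dyadic $t'>\tau$. For large $n$ they lie on the arc shared by $\beta_n$ and $D_{t_n}$. Join them by a fixed crosscut of $\ell$.

For Brownian motion started in $\ell$, the exit times from $\beta_n$ converge in probability to the exit time from $\ell$. This is because the Green functions converge in $L^1$. So the two exits occur on the same side of the crosscut with high probability. The harmonic measures of the arc between $w_1$ and $w_2$ thus converge, from every starting point. It follows that $g_n(w_i)\to g(w_i)$.

*Step 4: contacts.* Consider the points $w\in\partial D_t$ that lie on every $\partial D_{t_n}$. Let $v_n(w)$ be the length along $\partial D_{t_n}$ from the root of $\beta_n$ to $w$.

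The flow over a short time after $\tau$ is uniformly close to the identity in probability. The inner arc of the largest bead converges to the arc opened by the sawtooth at $\tau$. So $v_n$ converges in probability to a limit $v$, where we view lengths modulo $L_\tau$. By Section 5.4, $v$ is a function of $(L,U)$.

Every point of $\partial\ell\cap\partial D_t$ is among these points $w$. Lengths along the shared arc agree from both sides. By Steps 2 and 3, differences of $v$ between such points are lengths along $\partial\ell$.

After time $\tau$ the exploration starts afresh in $D_\tau$. So the sets $\partial\ell\cap\partial D_{t'}$ become dense in $\partial\ell$ as $t'\downarrow\tau$, and almost surely avoid its root. The opened arc has length $\nu(\partial\ell)$ by (X1). Hence $v(w)$ is the length along $\partial\ell$ from its root to $w$, and lies in $(0,\nu(\partial\ell))$.

Conversely, suppose that $w$ lies on every $\partial D_{t_n}$ and that $v(w)\in(0,\nu(\partial\ell))$. Then $w\in\partial D_\tau$, since $D_{t_n}\uparrow D_\tau$. By density, $w$ lies between two points of $\partial\ell$ on some $\partial D_{t'}$. Common boundary points of nested domains occur in the same cyclic order, so $w\in\partial\ell$. This identifies the contact relation.

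*Step 5: independence.* Steps 2–4 also show that $\beta_n$ converges to $\ell$ as a rooted surface. Given all the level-$n$ diagrams and base points, the upper cells are independent rooted disks by Corollary 4.2. The first-generation lengths and angles are limits in probability of functions of these data. Passing to the limit for finitely many loops proves the first claim. The restrictions of $\Phi$ to the loops are independent GFFs by construction. ∎

We can now repeat this section inside every loop, starting from its root. This defines $U_b$ for all branch points. In a loop of label $m$, we shift the time grid so that it consists of the times at which the label is dyadic. This only shortens the first step, and the estimates are unchanged.

## 6 Mating of trees for $\kappa=4$ in both directions

Let $\mathbf S$ be a rooted critical quantum disk of boundary length one, with an independent nested uniform CLE$_4$ exploration and its ordering coins, viewed modulo conformal maps. Let $X$ be its Brownian half-plane excursion from [AHPS], and let $U$ be its family of angles. Both are functions of $\mathbf S$.

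**Theorem 6.1.**

*(i) Given $X$, the angles $U_b$ are independent and uniform on $\mathbb R/\mathbb Z$.*

*(ii) $\mathbf S$ is almost surely a measurable function of $(X,U)$.*

### 6.1 Proof of Theorem 6.1

Apply Propositions 5.4 and 5.7 to successive generations. They show that the angles are independent and uniform given the entire tree of lengths. The coins are independent of $(h,\Phi)$ and the root, and $X$ is a function of the lengths and the coins. This proves (i).

For (ii), let $\mathbf S,\mathbf S'$ be conditionally independent given $(X,U)$. It suffices to show that $\mathbf S=\mathbf S'$. Embed both so that the boundary points at lengths $0$, $1/3$ and $2/3$ from the root are the cube roots of unity. This embedding depends only on the rooted quantum surface, so $\Phi$ and $\Phi'$ are still GFFs.

By (X2) and Corollary 5.2, there is a bijection $T\mapsto T'$ from $\mathcal T$ to $\mathcal T'$ that preserves inclusions, labels, lengths and areas. Let $\psi_T:\partial T\to\partial T'$ preserve length and base points. We check that these maps respect all contacts.

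A loop does not touch the boundary of the domain in which it is sampled. So a contact between different generations passes through the loop that separates them. It therefore suffices to consider the exploration of a single domain, which is $\mathbb D$ or a loop. There are four cases.

- For two nested unexplored domains, including the initial one, the contact relation is a function of $(X,U)$ by Section 5.4.
- Two unexplored domains that are not nested have disjoint closures, by (T1) applied at the earlier of their two times.
- For a loop and a descendant of the domain left just after its discovery, the contact relation is a function of $(X,U)$ by Proposition 5.7.
- There are no other contacts involving a loop. Loops are pairwise disjoint and do not touch the boundaries of their ancestors at grid times. Any other unexplored domain is separated from the loop at some grid time before its discovery, and (T1) applies.

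So the maps $\psi_T$ combine into an isomorphism. Theorem 3.1 gives a conformal map $\varphi$ that agrees with $\psi_{\mathbb D}$ on $\partial\mathbb D$. It fixes three boundary points, so it is the identity. Hence $\Phi=\Phi'$, and the two explorations coincide.

Moreover, $T=T'$ for each $T\in\mathcal T$ that is a cell of the nested ALE, and $\mu(T)=\mu'(T)$ for these cells. In Step 3 of Section 3.3, the label around a fixed point performs a simple random walk. The next terminal cell around that point belongs to $\mathcal T$ with conditional probability at least $1/3$. So a fixed point almost surely lies in infinitely many such cells.

By independence, the same holds for $\mu$-almost every point and for $\mu'$-almost every point. These cells are nested or disjoint, and their diameters tend to zero. It follows that $\mu=\mu'$.

The field is determined by its critical area measure [Vih], so $h=h'$. Finally, the coins can be read from the order of the sub-excursions of $X$. Thus $\mathbf S=\mathbf S'$. ∎

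### 6.2 Discussion and outlook

Theorem 6.1 constructs a critical quantum disk and an independent nested CLE$_4$ from a Brownian excursion and a sequence of independent uniform variables. The same data determine the GFF $\Phi$, and every other conformally covariant function of $(h,\Phi)$.

Our proof shows that the reconstruction map exists, but does not give a discrete embedding that converges to it. It would be interesting to find one.

For the $O(2)$ loop model on planar maps, the theorem suggests which statistics characterize the limit: the perimeters in a uniform peeling exploration, together with the positions of the large peeling events. We do not address the convergence of such models here.
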